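\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=.9in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}

\title{Convergence of time averages and finiteness of SRB measures\\ for quasi-periodically forced Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
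We consider the two-dimensional Navier--Stokes equations at any viscosity, driven by a typical smooth quasi-periodic force. We prove that for almost every initial condition, either the time averages converge to a hyperbolic ergodic measure, which is an SRB measure or a sink, or all their limits have a zero Lyapunov exponent. In both cases the limits satisfy Pesin's entropy formula. In the absence of zero exponents, finitely many SRB measures and sinks describe almost all solutions. No invariant splitting, inertial manifold or Lyapunov regularity is assumed. The results hold for a class of dissipative maps of Hilbert spaces.
\end{abstract}

\section{Introduction and Setting}

A dissipative PDE may have a great many invariant measures, and one wants to know which of them are seen by typical solutions. Ruelle proposed that turbulent flows are described by SRB measures; see \cite{ER}. In finite dimensions the same expectation underlies two conjectures. Viana's \cite{V} says that nonzero Lyapunov exponents produce physical measures. Palis's \cite{P} says that for most systems, finitely many such measures describe almost all orbits.

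Blumenthal and Young \cite{BY2} established one half of this picture in Banach spaces. From the absolute continuity of the stable foliation they deduced that a hyperbolic SRB measure, if there is one, is seen by a non-negligible set of initial conditions. This paper is about the other half: showing that what typical solutions see is an SRB measure.

For deterministic PDEs, SRB measures have been constructed under strong geometric hypotheses, such as rank one structure \cite{LWY} or partial hyperbolicity \cite{LLL}. Without such hypotheses, a positive exponent on a set of positive area gives an SRB measure for $C^\infty$ surface diffeomorphisms \cite{B3}. In higher dimensions it gives a weaker object \cite{BB}, and a counterexample to Viana's conjecture has recently appeared \cite{X}. Much more is known for systems driven by noise \cite{LY}. In particular, Lian, Liu, Lu and Zhang \cite{LLLZ} have shown that for the randomly forced Navier--Stokes equations, a positive exponent implies the SRB property. Those results rest on the independence of the force at different times. The forces considered here are smooth and quasi-periodic. They have zero entropy, and their past determines their future.

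\bigskip
Our setting is the following. Let $H,U$ be separable Hilbert spaces and let $\Ec=L^2(0,1;U)$. We are given a map $S:H\times\Ec\to H$, where $S(x,\eta)$ is thought of as the solution at time $1$ with initial condition $x$ and force $\eta$. When a sequence of forces is understood, $S^n$ is the composition of $n$ consecutive maps $S(\cdot,\eta_t)$. We are also given a nondegenerate Gaussian measure $\gamma$ on $H$, with covariance $Q$. We assume:
\begin{itemize}
\item[(H1)] $S$ is $C^\infty$, and $S(\cdot,\eta)$ and $D_xS(x,\eta)$ are injective.
\item[(H2)] $S$ maps bounded sets to relatively compact sets. For $\eta$ in any bounded set, $|S(x,\eta)|\le q|x|+C$ with $q<1$.
\item[(H3)] $D_\eta S(x,\eta)$ has dense range.
\item[(H4)] For $\gamma$-a.e.\ $x$, every compact $Y\subset\Ec$, every orthogonal projection $P$ of finite rank and every $\kappa>0$, there is $C$ such that
\[
|Q\,(DS^n(x))^*w|\ge \exp(-e^{Cn})\,|w|
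\]
for all $n\ge1$, all forces in $Y$, and all $w$ with $|Pw|\ge\kappa|w|$.
\end{itemize}
By (H2), $D_xS$ is compact. Condition (H4) is a weak quantitative form of backward uniqueness.

Fix $d\ge1$ and $\alpha\in\T^d$ such that rotation by $\alpha$ is minimal and $\operatorname{dist}(n\alpha,0)\ge c_0n^{-p_0}$ for all $n\ge1$. Almost every $\alpha$ qualifies. A function $g\in C^\infty(\T\times\T^d;U)$ defines the quasi-periodic forces $t\mapsto g(t,\theta+t\alpha)$. Let $G(\theta)\in\Ec$ be the restriction of this force to $[0,1]$. The time-one map of the forced system is
\[
F(\theta,x)=\big(\theta+\alpha,\ S(x,G(\theta))\big).
\]
The \emph{limit measures} of $z=(\theta,x)$ are the weak accumulation points of $\frac1n\sum_{t<n}\delta_{F^tz}$. If $\nu$ is the only one, $z$ is in the \emph{basin} of $\nu$. Lyapunov exponents always refer to the cocycle $D_xS$, so the trivial exponents along $\T^d$ are not counted. Here is a rough form of the results.

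\bigskip\noindent
{\bf Provisional Theorem.} {\it Consider the 2D Navier--Stokes equations on a torus or a smooth bounded domain, at any viscosity. For almost every $g$ the following hold.
\begin{itemize}
\item[(a)] The limit measures of almost every solution satisfy Pesin's entropy formula.
\item[(b)] Almost every solution either lies in the basin of a hyperbolic ergodic SRB measure or sink, or has only limit measures with a zero exponent almost everywhere.
\item[(c)] If no ergodic measure satisfying the entropy formula has a zero exponent, then there are finitely many ergodic SRB measures and sinks, and their basins cover almost all initial conditions.
\end{itemize}}

\medskip
``Almost every $g$'' is meant as in the theory of prevalence \cite{HSY}. There is one compactly supported probability measure on $C^\infty$ such that the statements hold almost surely for each of its translates. The good forces are therefore dense, and include arbitrarily small two-frequency perturbations of any steady force. We do not prove that the exponents are positive, or nonzero, for any particular force, and exactly steady forces are not covered.

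The proof has two parts. A random smooth function, read along a rotation, looks for a finite time like very weak independent noise. Afterwards the same randomness is used again. We show that the reuse does not affect large deviation bounds, because the system can remember very little about the force. The idea of recycling randomness against a machine with small memory comes from Nisan's pseudorandom generator \cite{N}. We implement it with a coupling by stabilizing controls, as in \cite{Sh,KNS}. Part (a) then follows from Yomdin's estimate \cite{Y}, used much as in \cite{CY,B2}.

The second part gives (b) and (c). By absolute continuity, a short hyperbolic stretch of orbit has a definite chance of being followed by a far longer one. We iterate this through all time scales, until a stretch is long enough to magnify the randomness of the initial condition. A density argument in the style of \cite{ABV} finishes the proof.

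Section 2 contains preliminaries, and Section 3 the comparison with independent noise. Part (a) is formulated precisely as {\bf Theorem A} in Section 4. Section 5 treats hyperbolic geometry. Parts (b) and (c) are {\bf Theorems B} and {\bf C} in Section 6. {\bf Theorem D} in Section 7 verifies (H1)--(H4) for the Navier--Stokes equations.

\section{Preliminaries}

\subsection{The measure on forces}

Choose functions $f_j(s)=b_j(s)e_j$, with $b_j\in C_c^\infty(0,1)$ and $e_j\in U$, whose span is dense in $\Ec$. Scale them so that $\|f_j\|_{C^j}\le1$. We regard $s\in\R^J$ as the force $\sum_{j\le J}s_jf_j$.

For $i\ge1$ let $w_i=c_02^{-(i+1)p_0}/10$, and let $P_i\subset\T^d$ be a $w_i$-dense set of cardinality $O(w_i^{-d})$. For $p\in P_i$ let $\chi_{i,p}$ be a bump function equal to $1$ on $B(p,w_i)$ and supported in $B(p,2w_i)$, with $C^r$ norm $O(w_i^{-r})$ for each $r$. Fix an \emph{arbitrary} smooth $g_0$, with associated function $G_0$, and put
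\begin{equation}\label{eq:G}
G(\theta)=G_0(\theta)+\sum_{i\ge1}2^{-i^2}\sum_{p\in P_i}\sum_{j\le i}\xi_{i,p,j}\,\chi_{i,p}(\theta)f_j .
\end{equation}
This comes from a smooth $g$. Indeed, $\chi_{i,p}(\theta)f_j$ corresponds to the function $\chi_{i,p}(\varphi-s\alpha)f_j(s)$ of $(s,\varphi)\in[0,1]\times\T^d$, which is smooth on $\T\times\T^d$, and the series converges in every $C^r$.

Under $\PP$, the coefficients $\xi_{i,p,j}$ are independent and uniform on $[-1,1]$. The law of $g-g_0$ does not depend on $g_0$, and its support is compact and contains $0$. We call $i$ the \emph{level} of $\xi_{i,p,j}$, and write $\xi_{<i}$ for the coefficients of level less than $i$.

We also use a law $\PP_i$. It is defined like $\PP$, except that at each level $m>i$ the interval $[-1,1]$ is enlarged by the factor $1+2^{-m^2}$. Level $m$ has $e^{O(m)}$ coefficients, so
\begin{equation}\label{eq:dom}
\PP\le C\,\PP_i\qquad\text{uniformly in $i$, also conditionally on }\xi_{<i}.
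\end{equation}
Write $\theta_t=\theta+t\alpha$ and $\eta_t=G(\theta_t)$. The choice of $w_i$ gives the following property.
\begin{itemize}
\item[(Ind)] A coefficient of level $\ge i$ enters at most one of any $2^{i+1}$ consecutive forces $\eta_t$. Given $\xi_{<i}$, these forces are therefore independent, under both $\PP$ and $\PP_i$.
\end{itemize}

Let $Y\subset\Ec$ be the compact set of all values of \eqref{eq:G} with coefficients in $[-2,2]$. By (H2) there is a compact set $X$ with $S(X\times Y)\subset X$, which each $x\in H$ enters by a time $t_0(x)$ for all forces in $Y$. Fix $D\ge2$ such that the first two derivatives of $S$ are bounded by $D/4$ on the $1/D$-neighborhood of $X\times Y$. Some sets below are analytic or coanalytic rather than Borel, so all measures are taken to be complete.

\subsection{Entropy and SRB measures}

The multiplicative ergodic theorem applies to $D_xS$ and its exterior powers \cite{R,Th}. Let $\Lambda^+(\mu)$ be the integral of the sum of the positive exponents of an invariant probability measure $\mu$. We call $\mu$ a \emph{Pesin measure} if $h_\mu(F)=\Lambda^+(\mu)$.

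An ergodic measure is \emph{hyperbolic} if it has no zero exponent, and a \emph{sink} if all its exponents are negative. It is an \emph{SRB measure} if it has a positive exponent and absolutely continuous conditional measures on unstable manifolds.

\begin{thm}[\cite{Th}; \cite{LMZ}, Theorem A]\label{thm:cited}
Let $f$ be an injective $C^2$ map of a separable Banach space, with injective compact derivatives. Let $\nu$ be an ergodic measure on a compact set $\mathcal A=f(\mathcal A)$ of finite box dimension. Then $h_\nu(f)$ is at most the sum of the positive exponents. If there is a positive exponent, equality holds if and only if $\nu$ is an SRB measure.
\end{thm}

Without zero exponents, the last assertion is due to \cite{BY1} for maps and to \cite{LS,LZ} for skew products.

To apply the theorem, embed $\T^d$ in $\mathbb C^d$, extend the rotation linearly, and extend $G$ smoothly. This adds only zero exponents, and unstable manifolds lie in the fibers $\{\theta\}\times H$. The set $\mathcal A=\bigcap_nF^n(\T^d\times X)$ has finite box dimension by \cite{M}. It follows that $\mu$ is a Pesin measure if and only if almost all its ergodic components are. A hyperbolic ergodic Pesin measure is the same thing as a hyperbolic ergodic SRB measure or a sink.

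\subsection{Two consequences of compactness}

\begin{lem}\label{lem:cover}
For each $T\ge1$ there are at most $e^{CT}$ points $y_a\in X$, Borel functions of the forces $(\eta_0,\dots,\eta_{T-1})\in Y^T$, such that the balls $B(y_a,2^{-T})$ cover $S^T(X)$.
\end{lem}

\begin{proof}
The union over $X\times Y$ of the images of the unit ball under $D_xS$ is relatively compact. So it is covered by some number $N$ of balls of radius $1/8$. By Taylor's formula, for small $r$ and $x\in X$, the image of $B(x,r)\cap X$ is covered by $N$ balls of radius $r/2$ centered in $X$. Start from a finite cover of $X$ and iterate. For a Borel choice, take the first tuple from a countable dense subset of $X$ whose open balls cover $S^T(X)$.
\end{proof}

\begin{lem}\label{lem:feed}
There are $J,C,r_1>0$ and a Borel map $\Phi$, taking finitely many values, from $X\times Y$ to the bounded operators $H\to\R^J$, with the following property. If $(x,\bar\eta)\in X\times Y$ and $|x'-x|,|\eta-\bar\eta|,|e|\le r_1$, then
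\[
\big|S\big(x',\eta+e+\Phi(x,\bar\eta)(x'-x)\big)-S(x,\eta)\big|\le\tfrac12|x'-x|+C|e| .
\]
\end{lem}

\begin{proof}
At a given point, approximate $D_xS$ by an operator of finite rank. By (H3) there is then a $\Phi$ with $\|D_xS+D_\eta S\,\Phi\|<1/2$. This inequality holds on a ball around the point. Now use the compactness of $X\times Y$ and the mean value theorem.
\end{proof}

\section{Preparation: from independent to quasi-periodic forces}

A \emph{segment} is a finite sequence $(\theta_t,x_t,\eta_t)$ in $\T^d\times X\times Y$ with $\theta_{t+1}=\theta_t+\alpha$ and $x_{t+1}=S(x_t,\eta_t)$. Its forces need not come from any $G$. Segments of equal length are compared in the sup metric.

Let $\Uc$ be a set of segments of a given length. We write $N_n(\Uc)$ for the number of segments in $\Uc$ that occur during $[0,n)$ along the $F$-orbit of $(\theta,x)$. We write $\Uc^{l}$ for the open neighborhood of $\Uc$ of radius
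\[
\rho_l=\exp(-2^{l/3}).
\]
The next result extends a bound proved up to time $2^i$, while the forces are independent, to all later times.

\begin{prop}\label{prop:transfer}
For each large $i$, let $\Uc_i$ be a set of segments of a common length at most $2^{i/5}$. It may depend on $\xi_{<i}$. Suppose there are constants $\kappa_i\in[2^{-i/5},1]$ and $\beta_i\ge0$ such that
\begin{equation}\label{eq:hyp}
\EE_i\big[\exp(\kappa_iN_{2^i}(\Uc_i^{i}))\,\big|\,\xi_{<i}\big]\le\exp(\kappa_i\beta_i2^i)\qquad\text{for all }(\theta,x)\in\T^d\times X .
\end{equation}
Then there is a $\PP$-a.s.\ finite $i_0(\xi)$ with the following property. For each $(\theta,x)\in\T^d\times H$, almost surely, for all large $n$,
\[
N_n(\Uc_i)\le3(\beta_i+2^{-i/5})\,n\qquad\text{whenever } i_0(\xi)\le i\le\log_2n .
\]
\end{prop}

\begin{proof}
Fix a large $i$. For $l\ge i$ put
\[
W^l_n(\theta,x)=\exp\big(\kappa_iN_n(\Uc_i^l)\big),\qquad
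Z_l=\sup_{\T^d\times X}\EE_l\big[W^l_{2^l}\,\big|\,\xi_{<l}\big].
\]
By lower semicontinuity, the supremum may be taken over a countable set. Write $n=2^l$ and $T=\lceil2^{l/2}\rceil$. We will show that
\begin{equation}\label{eq:rec}
Z_{l+1}\le e^{CT}Z_l^2\qquad\text{with $\PP$-probability at least }1-e^{-T}.
\end{equation}

\emph{Step 1: reduction to finitely many initial conditions.} Take a $(2D)^{-T}$-dense set of at most $e^{CT}$ phases $\theta'$. Let $y_a(\theta')$ be the points given by Lemma \ref{lem:cover} for the forces $G(\theta'+t\alpha)$, $t<T$. We claim that for all $(\theta,x)\in\T^d\times X$,
\begin{equation}\label{eq:R}
\EE_{l+1}\big[W_n^{l+1}(\theta,x)\,\big|\,\xi_{\le l}\big]\ \le\ R:=Ce^T\sum_{\theta',a}\EE_l\big[W^l_n(\theta'+T\alpha,y_a(\theta'))\,\big|\,\xi_{\le l}\big].
\end{equation}

Let $\theta'$ be the phase nearest to $\theta$. For $T\le t<T+n$ choose $p_t\in P_{l+1}$ with $\chi_{l+1,p_t}(\theta'+t\alpha)=1$, and let $s_t=(\xi_{l+1,p_t,j})_{j\le J}$. Freeze all other coefficients. For both phases, $s_t$ enters only the $t$-th of the first $T+n$ forces.

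Let $x_t$ be the trajectory of $(\theta,x)$. Then $x_T$ is within $C2^{-T}$ of some $y_a(\theta')$, and neither point depends on the $s_t$. Put $x'_T=y_a(\theta')$ and define recursively
\[
s'_t=s_t+2^{(l+1)^2}\Phi(x_t,\bar\eta_t)(x_t'-x_t),\qquad x'_{t+1}=S(x'_t,\eta'_t).
\]
Here $\bar\eta_t$ is $G(\theta+t\alpha)$ computed with $s_t=0$, and $\eta'_t$ is $G(\theta'+t\alpha)$ computed with $s'_t$. Thus
\[
\eta_t'=\eta_t+e_t+\Phi(x_t,\bar\eta_t)(x'_t-x_t),\qquad |e_t|\le C|\theta-\theta'|.
\]
By Lemma \ref{lem:feed}, the two segments remain $C2^{-T}$-close. This is less than $\rho_l-\rho_{l+1}$, so
\[
W_n^{l+1}(\theta,x)\big|_{s}\le e^T\,W^{l+1}_n(\theta_T,x_T)\big|_s\le e^T\,W^l_n(\theta'+T\alpha,x'_T)\big|_{s'} .
\]
Moreover $|s'_t-s_t|\le2^{-(l+1)^2}$, so $s'$ lies in the enlarged cube used by $\PP_l$. Since $s'_t-s_t$ depends only on the $s_u$ with $u<t$, the map $s\mapsto s'$ is injective and preserves Lebesgue measure. Integrating in $s$, and then in the frozen coefficients of level $>l$, gives \eqref{eq:R}.

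\emph{Step 2: fixing level $l$.} By (Ind), given $\xi_{<l}$, the point $y_a(\theta')$ is independent of the next $n$ forces. Hence $\EE[R\mid\xi_{<l}]\le e^{CT}Z_l$. By Markov's inequality, $R\le e^{(C+1)T}Z_l$ with probability at least $1-e^{-T}$.

Now split $[0,2n)$ into halves. At most $T$ segments meet both, so (Ind) at level $l+1$ and \eqref{eq:R} give $Z_{l+1}\le e^TR^2$. This proves \eqref{eq:rec}.

\emph{Step 3: conclusion.} The failure probabilities in \eqref{eq:rec} are summable over all pairs $l\ge i$. So there is an a.s.\ finite $i_0(\xi)$ such that \eqref{eq:rec} holds for all $l\ge i\ge i_0$. Together with \eqref{eq:hyp}, this gives
\begin{equation}\label{eq:Z}
2^{-l}\log Z_l\le\kappa_i\beta_i+C2^{-i/2}.
\end{equation}

Fix $(\theta,x)$ and let $2^l\ge t_0=t_0(x)$. Consider the event that \eqref{eq:Z} holds and yet more than $(\beta_i+2^{-i/5})2^l$ segments in $\Uc_i$ occur during $[t_0,t_0+2^l)$. By \eqref{eq:dom}, (Ind) and Markov's inequality, its probability is at most
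\[
C\exp\big(-2^l(2^{-2i/5}-C2^{-i/2})\big).
\]
This is summable over $l\ge i$ and large $i$. Apply the Borel--Cantelli lemma and take $2^{l-1}<n\le2^l$. The first $t_0$ times are harmless because $2^{-i/5}n\ge n^{4/5}$.
\end{proof}

\section{The entropy formula}

{\bf Theorem A.} {\it Assume (H1)--(H3). For $\PP$-a.e.\ $\xi$ there is a compact set $\Kc(\xi)$ of Pesin measures with the following property. For each $(\theta,x)\in\T^d\times H$, almost surely, all limit measures of $(\theta,x)$ belong to $\Kc(\xi)$.}

\medskip
The initial condition is arbitrary; it may be a fluid at rest. By Fubini's theorem, for a.e.\ force the conclusion holds at $\Leb\times\gamma$-a.e.\ point. We use the following form of Yomdin's estimate, which is proved in the Appendix.

\begin{lem}\label{lem:yomdin}
Given $k\ge1$ and $\e>0$, there are $r,\delta,C$ with the following property. Let $\sigma:[-1,1]^k\to X$ be smooth, with derivatives of orders $1,\dots,r$ bounded by $\delta$. For any forces in $Y$ and any points $w_1,\dots,w_n$,
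\[
\int_{\{s\,:\,|S^t\sigma(s)-w_t|\le\delta,\ 1\le t\le n\}}\operatorname{Jac}(S^n\circ\sigma)\,ds\le Ce^{\e n}.
\]
\end{lem}

\begin{proof}[Proof of Theorem A]
We describe countably many \emph{tests}, each of which detects segments with more expansion than entropy. Choose $k\ge1$, a set $I$ of $k$ indices, and rationals $0<h<\Lambda$. Let $\e=(\Lambda-h)/3$, take $\delta$ from Lemma \ref{lem:yomdin}, and fix a finite $\delta/4$-dense set $\Nc\subset X$. Finally, choose $m\ge1$ and a positive rational probability vector $q$ on $\Nc^m$.

Call a word $w\in\Nc^M$ \emph{simple} if
\[
-\sum_{t=0}^{M-m}\log q(w_t,\dots,w_{t+m-1})\le mhM .
\]
For such a word, the sum over some residue class of $t$ modulo $m$ is at most $hM$. Hence there are at most $m|\Nc|^{2m}e^{hM}$ simple words.

Let $M=i^3$. Let $\Uc_i$ be the open set of segments $(\theta_t,x_t,\eta_t)_{t<M}$ which stay at distance less than $\delta/2$ from a simple word and satisfy
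\[
\Big|\bigwedge_{j\in I}DS^{M-1}(x_1)\,D_\eta S(x_0,\eta_0)f_j\Big|>e^{\Lambda M}.
\]
For large $i$, segments in $\Uc_i^i$ satisfy the same conditions with $\delta$ and $\frac12e^{\Lambda M}$.

\emph{These segments are rare.} Fix $(\theta,x)\in\T^d\times X$ and $p$ with $\chi_{i,p}(\theta)=1$. Freeze all coefficients except $s=(\xi_{i,p,j})_{j\in I}$. Among the first $M$ forces, $s$ enters only $\eta_0$. Apply Lemma \ref{lem:yomdin} to $\sigma(s)=x_1$, once for each simple word. The set of $s$ for which the segment lies in $\Uc_i^i$ then has probability at most
\[
C\,2^{ki^2}e^{(h+\e-\Lambda)M}\le e^{-\e M}.
\]

Write $N_{2^i}(\Uc^i_i)=\sum_{a<M}N^{(a)}$, according to the starting time modulo $M$. By (Ind),
\[
\EE_i[\exp N^{(a)}\mid\xi_{<i}]\le(1+2e^{-\e M})^{2^i/M}.
\]
By convexity, \eqref{eq:hyp} holds with $\kappa_i=1/M$ and $\beta_i=2e^{-\e M}$.

Let $B_i\subset\T^d\times X$ be the open set of points whose initial segment lies in $\Uc_i$. Define $\Kc(\xi)$ as the set of invariant probability measures $\mu$ such that, for every test,
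\[
\mu(B_i)\le3(\beta_i+2^{-i/5})\qquad\text{for all } i\ge i_0(\xi),
\]
where $i_0$ depends on the test. This set is compact. By Proposition \ref{prop:transfer}, it contains the limit measures as claimed.

\emph{Each $\mu\in\Kc(\xi)$ is a Pesin measure.} By Fatou's lemma, $\mu(\liminf_iB_i)=0$ for every test. So almost every ergodic component $\nu$ of $\mu$ has the same property. Suppose that such a $\nu$ has $h_\nu(F)<\Lambda^+(\nu)$. Choose rationals $h<\Lambda$ strictly between these numbers, and let $k$ be the number of positive exponents.

Code each point by a nearest element of $\Nc$. The resulting process has entropy less than $h$, so there are $m,q$ with $-\int\log q\,d\nu<mh$. By Birkhoff's theorem, the word of $\nu$-a.e.\ point is simple for all large $M$.

At $\nu$-a.e.\ point, every vector of $\bigwedge^kH$ outside a proper closed subspace grows at rate $\Lambda^+(\nu)$. By (H3), the vectors $\bigwedge_{j\in I}D_\eta S\,f_j$ have dense span, so one of them grows at this rate. Thus $\nu(\liminf_iB_i)>0$ for some test, a contradiction.
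\end{proof}

Suppose that $\limsup\frac1n\log\|DS^n(x)\|>0$ for a solution to which Theorem A applies. By subadditivity, one of its limit measures has $\Lambda^+>0$. By Theorem \ref{thm:cited}, $F$ then has an ergodic SRB measure.

\section{Hyperbolic segments and absolute continuity}

An SRB measure depends on all the coefficients $\xi$, whereas Section 3 concerns finite segments. So we describe hyperbolicity in terms that do not mention a measure.

\subsection{Templates and runs}

A \emph{template} consists of the following data:
\begin{itemize}
\item integers $k\ge0$ and $\ell,L_0\ge1$, and rationals $\la,b,c\in(0,1)$;
\item a point $x_*\in H$ and a bounded projection $\pi$ onto a $k$-dimensional space $E$, taken from fixed countable dense families;
\item a ball $O_1\subset\T^d$ with rational center and radius.
\end{itemize}
There are countably many templates. We write $O_a$ for the ball concentric with $O_1$ and $a$ times as large, and put $\e=\la/100$. Depending on $k,\la,\ell,D$, we fix in turn a small $\delta$, a large $K$ and a much smaller $r$. If $k=0$, discs are points and volume is counting measure.

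\begin{defn}
Let $a\in\{1,2,3,4\}$. A segment is \emph{$a$-hyperbolic} if it admits \emph{charts} as follows:
\begin{itemize}
\item[(i)] numbers $\ell_t\ge1$ with $e^{-\e}\le\ell_{t+1}/\ell_t\le e^\e$;
\item[(ii)] splittings $H=E^u_t\oplus E^s_t$ with $\dim E^u_t=k$, and norms $|v|_t=\max(|v^u|_t,|v^s|_t)$ with $|v|\le|v|_t\le\ell_t|v|$;
\item[(iii)] operators $A_t$ respecting the splittings, which in these norms expand $E^u_t$ by at least $e^\la$, have norm at most $e^{-\la}$ on $E^s_t$, and satisfy $\|D_xS(x_t,\eta_t)-A_t\|<a\delta$.
\end{itemize}
A time $t$ is \emph{regular} if $\ell_t\le\ell$ and the projection $v\mapsto v^u$ is within $\delta$ of $\pi$. A regular time is a \emph{return} if also $|x_t-x_*|<a\delta r$ and $\theta_t\in O_a$.

An \emph{$a$-link} is an $a$-hyperbolic segment from a regular time to a return. An \emph{$a$-run} of length $L$ is an $a$-hyperbolic segment on $[0,L]$ such that $0$ is regular and $[0,L')$ contains at least $bL'$ returns whenever $L_0\le L'\le L$.
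\end{defn}

Links and runs of a given length form open sets. An initial part of a run is a run. We speak of an \emph{infinite run} when all initial parts are runs. The index $a$ leaves room for perturbation:
\begin{itemize}
\item[(Per)] If $a\le3$ and an $a$-hyperbolic segment is changed by at most $\delta/(D\ell_t)$ at each time $t$, it becomes $(a+1)$-hyperbolic with the same charts.
\end{itemize}
In particular, a change of size $e^{-CL}$, with $C$ depending on the template, turns an $a$-link or $a$-run of length $L$ into an $(a+1)$-link or $(a+1)$-run. Hyperbolicity, and Lemma \ref{lem:graph} below, also make sense for trajectories within $1/(2D)$ of $X$.

An \emph{admissible disc} is a set $\{x_*+e+\phi(e):e\in E,\ |e|\le2r\}$, where $\phi$ takes values in $\ker\pi$ and
\[
|\phi|\le r,\qquad\|D\phi\|\le\delta^{1/2},\qquad\operatorname{Lip}(D\phi)\le K.
\]
Its \emph{core} is the part with $|e|\le r$. Proportions of an admissible disc are measured in the coordinate $e$.

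\subsection{Iterated discs}

Consider a $4$-hyperbolic segment. The \emph{slope} of a vector $v$ is $|v^s|_t/|v^u|_t$. The \emph{curvature} of a graph over $E^u_t$ is the local Lipschitz constant of its derivative, in the chart norm. The \emph{box} at time $t$ is $\{x:|x-x_t|_t\le\delta/(D\ell_t)\}$. The next lemma collects the usual graph transform estimates; compare \cite[Sect.~3.2]{BY2}. Its constants depend only on $k,\la,D$.

\begin{lem}\label{lem:graph}
Let $\Gamma_0$ be a $k$-disc through $x_0$, contained in the box, with chords of slope at most $1/2$ and curvature at most $\kappa_0$. Suppose that its projection to $E^u_0$ contains the ball of radius $r_0$ about that of $x_0$. Let $\Gamma_t$ be the image of those points of $\Gamma_0$ that stay in the boxes up to time $t$. Then:
\begin{itemize}
\item[(a)] chords of $\Gamma_t$ have slope at most $\frac12e^{-\la t}+C\delta$, and contract by $e^{-\la/2}$ at each backward step;
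\item[(b)] $\Gamma_t$ is a graph of curvature at most $e^{-\la t}\kappa_0+C\ell_t$, whose domain contains the ball of radius $\min\{e^{\la t/2}r_0,\ \delta/(D\ell_t)\}$;
\item[(c)] over this ball, $\log\operatorname{Jac}(S^t|\Gamma_0)$ is a Lipschitz function of the image point, with constant $C\ell_t^3(1+\kappa_0e^{-\la t/4})$.
\end{itemize}
\end{lem}

\begin{proof}
In the box, the derivative is within $5\delta$ of $A_t$ and the second derivative is at most $D\ell_t$. So a slope $\varsigma\le1$ becomes at most $e^{-\la}\varsigma+5\delta$, and the unstable component expands by at least $e^{\la/2}$. Differentiating the graph transform gives $\kappa_{t+1}\le e^{-\la}\kappa_t+C\ell_t$. This proves (a) and (b).

Consider the plane which is the graph of $L:E^u_t\to E^s_t$, with $\|L\|\le1$. On it, the inverse of $D_xS$ has Hilbert norm at most $2\ell_t$. So the logarithm of the one-step Jacobian is $C\ell_t^2$-Lipschitz in $(x,L)$. Summing along the backward orbit, and using (a) and (b), gives (c).
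\end{proof}

There is a dual linear fact. Let $F_\tau$ be the graph of an operator $E^s_\tau\to E^u_\tau$ of norm at most $1/2$. Its preimages $F_t$ under the derivative are graphs of the same kind, and their vectors contract forward. If $F_\tau=E^s_\tau$, the norms of these operators are at most $C\delta$. We write $W_t$ for the projection onto $E^u_t$ along $F_t$.

\begin{defn}
Let $\sigma_t$ be a smooth map from an open subset of $\R^k$ to $H$. Given the forces, put $\sigma_u=S^{u-t}\circ\sigma_t$ for $u\ge t$. A \emph{crossing at time $\tau$} is a compact set $V$ that $\sigma_\tau$ maps diffeomorphically onto an admissible disc, such that the Jacobian of $\pi\circ\sigma_\tau$ varies by a factor of at most $K$ on $V$, and
\[
\diam V\le e^{-\la(\tau-t)/4},\qquad \diam\sigma_u(V)\le Kre^{-\la(\tau-u)/4}\quad(t\le u\le\tau).
\]
\end{defn}

The interior of a crossing is a connected component of $\{|\pi(\sigma_\tau-x_*)|<2r\}$. So distinct crossings at the same time have disjoint interiors. From now on, constants may depend on the template.

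\begin{lem}\label{lem:cross}
Let $[t,\tau]$ be a $4$-link, and take $F_\tau=E^s_\tau$. Let $B\ge2$, and let $\sigma_t$ be defined for $|e|<1/B$, with
\[
\sigma_t(0)=x_t,\qquad\|D\sigma_t\|,\|D^2\sigma_t\|\le B,\qquad|W_tD\sigma_t(0)e|\ge|e|/B .
\]
If $\tau-t\ge C\log B$, then $0$ is interior to a crossing at time $\tau$ of diameter at most $e^{-\la(\tau-t)/3}$.
\end{lem}

\begin{proof}
Take $t=0$ and split $D\sigma_0(0)e$ along $E^u_0\oplus F_0$. The first part grows at rate at least $\la/2$ and keeps slope at most $C\delta$. The second part contracts. So at a time $u=O(\log B)$, the vectors $D\sigma_u(0)e$ have slope at most $1/4$ and chart norm at least $|e|$.

The number $\ell_u$ and the first two derivatives of $\sigma_u$ near $0$ are at most $B^{O(1)}$. Hence, on a ball of radius $B^{-O(1)}$, the map $\sigma_u$ parametrizes a disc as in Lemma \ref{lem:graph}, with $r_0^{-1},\kappa_0\le B^{O(1)}$. This parametrization has distortion at most $2$ and a $2$-Lipschitz inverse.

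Apply Lemma \ref{lem:graph} from time $u$. At time $\tau$ we obtain a graph through $x_\tau$ of radius at least $\delta/(D\ell)$, slope $O(\delta)$ and curvature $O(\ell)$. Since $\tau$ is a return, this graph contains an admissible disc with $x_\tau$ in its interior. Let $V$ be the preimage of that disc.

The distortion bound follows from (c), and the diameter bounds from time $u$ onward follow from (a). The diameters of $V$ and of its images before time $u$ are at most $B^{O(1)}e^{-\la\tau/2}$, which is small enough.
\end{proof}

\subsection{The template of a hyperbolic Pesin measure}

The next lemma is the fiberwise form of the absolute continuity theorem of \cite{BY2}, and we follow the proof given there.

\begin{lem}\label{lem:ac}
Fix a sequence of forces and admissible discs $\Delta,\Delta'$. Let $Z\subset\Delta\cap B(x_*,\delta r)$ be compact. Suppose that the whole forward trajectory of each $y\in Z$ has $1$-hyperbolic charts in which time $0$ is regular. Let $Z'$ be the set of $x$ in the core of $\Delta'$ such that, for some $y\in Z$,
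\begin{equation}\label{eq:stable}
|S^tx-S^ty|\le Kre^{-\la t/2}\qquad\text{for all }t\ge0 .
\end{equation}
Then $\vol Z'\ge c'\vol Z$, where $c'>0$ depends only on $k,\la,\ell,D$.
\end{lem}

\begin{proof}
The set $Z'$ is compact. By the stable manifold theorem (\cite{R}; \cite[Sect.~3.1]{BY2}), through each $y\in Z$ there is a graph over the stable side of its box, with Lipschitz constant $O(\delta)$, which contracts by $e^{-\la/2}$ at each step. It meets $\Delta'$ at a point $p(y)\in Z'$. By (Per), the trajectory of $p(y)$ is $2$-hyperbolic with the charts of $y$.

Let $J_n(y)$ be the Jacobian of $S^n|\Delta$ at $y$, and $J'_n(y)$ that of $S^n|\Delta'$ at $p(y)$. The operators $L_t,L_t'$ describing the two tangent planes satisfy
\[
\|L_{t+1}-L'_{t+1}\|\le e^{-\la}\|L_t-L'_t\|+C\ell_te^{-\la t/2}.
\]
Hence $|\log(J_n/J'_n)|\le C\sum_t\ell_t^3e^{-\la t/2}\le C$.

Let $n$ be large and $\rho=e^{-\la n/4}$. Let $B(y)$ be the set of points of $\Delta$ that stay in the boxes of $y$ up to time $n$ and end within $3\rho$ of $S^ny$. Define $B'(y)\subset\Delta'$ in the same way, using $p(y)$ and the radius $\rho$. Since $\ell_n^4\rho\to0$, Lemma \ref{lem:graph} shows that at this scale the image discs are almost flat and the distortion is bounded. Thus
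\[
\vol B(y)\asymp\rho^k/J_n(y)\asymp\vol B'(y).
\]

Take a maximal disjoint family $B'(y_1),\dots,B'(y_m)$. For any $y\in Z$, the set $B'(y)$ meets some $B'(y_j)$. Backward contraction and \eqref{eq:stable} give
\[
|S^ty-S^ty_j|\le2\ell e^{\e n}\rho+2Kre^{-\la t/2}\quad(t\le n),\qquad|S^ny-S^ny_j|\le3\rho .
\]
So $y\in B(y_j)$. It follows that $\vol\bigcup_jB'(y_j)\ge c'\vol Z$. This union lies in an arbitrarily small neighborhood of $Z'$ when $n$ is large.
\end{proof}

\begin{prop}\label{prop:adapt}
Fix $\xi$, and let $\nu$ be a hyperbolic ergodic Pesin measure. There are a template and a set $\Theta_\nu\subset\T^d$ of positive measure, with $\Leb(O_4\setminus\Theta_\nu)<b/4$, such that:
\begin{itemize}
\item[(a)] the points that start an infinite $1$-run have positive $\nu$-measure;
\item[(b)] for $\theta\in\Theta_\nu$, every admissible disc has a subset of proportion at least $c$, lying in its core, whose points $x$ have $(\theta,x)$ in the basin of $\nu$. Those of them that lie in $X$ start infinite $1$-runs.
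\end{itemize}
The basin of $\nu$ has positive $\Leb\times\gamma$-measure.
\end{prop}

We say that such a template is \emph{adapted} to $\nu$.

\begin{proof}
Lyapunov norms for the cocycle $D_xS$ (see \cite[Sect.~2.3]{BY2}) give $k$, $\la$ and charts with $A_t=D_xS$ along $\nu$-a.e.\ orbit. Choose $\ell$, and then $\pi$ and $x_*$, so that the set $Z_0$ of points which are regular and satisfy $|x-x_*|<\delta r/2$ has positive measure.

Since $\nu$ projects to Lebesgue measure, $\nu|Z_0$ projects to a measure with a density $f$. Take $f_0>0$ such that $\{f\ge f_0\}$ has positive measure. By the density theorem we can choose $O_1$ with
\[
\Leb(O_4\setminus\{f\ge f_0\})<f_0\Leb(O_1)/100 .
\]
Let $Z_1=Z_0\cap\{\theta\in O_1\}$, and choose $b$ with $\nu(Z_1)/2<b<\nu(Z_1)$. Then $\Leb(O_4\setminus\{f\ge f_0\})<b/8$.

Fix $t_1$ with $Ke^{-\la t_1/2}<\delta/2$. Let $Z_2\subset Z_0$ consist of the $\nu$-generic points that visit $Z_1$ at least $bL$ times during $[t_1,L)$, for every $L\ge L_0$. As $L_0\to\infty$, these points exhaust $Z_0$ modulo a null set. They start infinite $1$-runs, which proves (a). A point that satisfies \eqref{eq:stable} with a point of $Z_2$ is in the basin of $\nu$. If it lies in $X$, it starts an infinite $1$-run with the same charts.

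The local unstable manifold of a point of $Z_2$ is a limit of graph transforms, so it contains an admissible disc. By Theorem \ref{thm:cited}, for $\nu$-a.e.\ point of $Z_2$ this disc meets $Z_2$ in positive volume. Let $\Theta_\nu$ be the projection to $\T^d$ of the set of points of $Z_2$ for which this volume exceeds $c''$. For $L_0$ large and $c''$ small, $\Theta_\nu$ contains $\{f\ge f_0\}$ up to measure $b/8$. Lemma \ref{lem:ac} now gives (b).

Finally, choose a $k$-plane close to $E$ inside the Cameron--Martin space of $\gamma$. Its translates through an open set of points contain admissible discs. The conditional measures of $\gamma$ on these translates have positive densities, so the last assertion follows from (b).
\end{proof}

\section{Convergence of time averages}

\subsection{Theorems B and C: formulation and outline of proof}

We assume (H1)--(H4).

\medskip\noindent
{\bf Theorem B.} {\it For $\PP$-a.e.\ $\xi$ and $\Leb\times\gamma$-a.e.\ $(\theta,x)$, one of the following holds:
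\begin{itemize}
\item[(i)] $(\theta,x)$ lies in the basin of a hyperbolic ergodic SRB measure or of a sink;
\item[(ii)] every limit measure of $(\theta,x)$ is a Pesin measure with a zero exponent almost everywhere.
\end{itemize}}

\noindent
{\bf Theorem C.} {\it For $\PP$-a.e.\ $\xi$, every limit of a sequence of distinct hyperbolic ergodic SRB measures or sinks is a Pesin measure with a zero exponent almost everywhere. In particular, suppose that no ergodic Pesin measure has a zero exponent. Then there are finitely many ergodic SRB measures and sinks, each has a basin of positive $\Leb\times\gamma$-measure, and these basins cover almost every point.}

\medskip
Both theorems follow from the next statement.

\begin{prop}\label{prop:capture}
The following holds for $\PP$-a.e.\ $\xi$. Given a template adapted to a measure $\nu$, and $\zeta>0$, there is $L$ such that $\Leb\times\gamma$-a.e.\ point whose orbit starts $1$-runs of length $L$ with upper frequency greater than $\zeta$ lies in the basin of $\nu$.
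\end{prop}

\begin{proof}[Proof of Theorems B and C assuming Proposition \ref{prop:capture}]
For each template that is adapted to some measure, fix one such measure. Suppose that the hyperbolic components of some $\mu\in\Kc(\xi)$ have positive weight. There are only countably many templates. So by Proposition \ref{prop:adapt}(a), for some adapted template and some rational $\zeta>0$, the points starting infinite $1$-runs have $\mu$-measure greater than $\zeta$. Let $\nu$ be the measure fixed for this template, and take $L$ from Proposition \ref{prop:capture}. The set $R_L$ of points starting $1$-runs of length $L$ is open in $\T^d\times X$, and $\mu(R_L)>\zeta$.

If $\mu$ is a limit measure of $(\theta,x)$, the orbit visits $R_L$ with upper frequency greater than $\zeta$. Outside countably many null sets, $(\theta,x)$ is then in the basin of $\nu$. Together with Theorem A, this proves Theorem B.

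Now let $\nu_n\to\mu$ be hyperbolic ergodic Pesin measures. Their basins have positive measure, so $\nu_n\in\Kc(\xi)$, and hence $\mu\in\Kc(\xi)$. If the hyperbolic components of $\mu$ have positive weight, then $\nu_n(R_L)>\zeta$ for large $n$. Almost every point in the basin of $\nu_n$ is then in the basin of $\nu$, so $\nu_n=\nu$. This proves the first assertion of Theorem C. The second follows from compactness and Theorem B.
\end{proof}

\noindent{\bf Outline.} Fix a template and a rational $\zeta$. In Sect.~6.2 we show that a link of length $i^3$ is followed, with definite probability, by a run of length $2^i$. In Sect.~6.3 we use this to pass from runs of a fixed length to runs whose length is a power of the elapsed time. In Sect.~6.4 we lengthen these twice more, to overcome the loss allowed by (H4). In Sect.~6.5 we fix the force and vary the initial condition.

\subsection{One trial}

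Let $\Theta(\xi)$ be the set of phases for which every admissible disc contained in $X$ has a proportion at least $c$ of points starting infinite $1$-runs. It contains $\Theta_\nu$ if the template is adapted to $\nu$. Put
\[
\Theta_i=\big\{\theta:\PP(\theta\in\Theta(\xi)\mid\xi_{<i})\ge\tfrac12\big\},\qquad M_i=\lfloor2^{i/100}\rfloor .
\]

As in Lemma \ref{lem:feed}, (H3) gives an integer $J$ and a Borel family of linear maps $R(x,\bar\eta):E\to\R^J$, taking finitely many values, such that $|D_\eta S(x,\eta)Re-e|\le\delta|e|$ for $\eta$ near $\bar\eta$.

Fix $(\theta,x)$, a large $i$, and times with $x_{t-1}\in X$ and $t+i^3\le\tau\le2^i$. Choose $p$ with $\chi_{i,p}(\theta_{t-1})=1$, and let $s=(\xi_{i,p,j})_{j\le J}$. Freeze the other coefficients entering $\eta_0,\dots,\eta_{\tau-1}$. Let $R=R(x_{t-1},\bar\eta)$, where $\bar\eta$ is $\eta_{t-1}$ computed with $s=0$.

Slice the cube $[-1,1]^J$ by planes parallel to $R(E)$. Parametrize each slice by $e\in E$, so that the force changes by $Re$. On a slice, $x_t$ is then a function $\sigma_t(e)$. We call the trial $(i,t,\tau)$ \emph{valid} if $s$ is interior to a crossing at time $\tau$ within its slice. Let $\Gc$ be generated by $\xi_{<i}$ and the coefficients entering $\eta_0,\dots,\eta_{t-2}$.

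\begin{lem}\label{lem:trial}
There is $c_1\in(0,1)$ such that the following hold for large $i$.
\begin{itemize}
\item[(a)] Given $\Gc$, the probability that $[t,\tau]$ is a $4$-link and the trial is not valid is at most $J2^{-i^2}$, under $\PP$ and $\PP_i$.
\item[(b)] Condition on $\Gc$, on the frozen coefficients, and on the crossing of a valid trial. If $\theta_\tau\in\Theta_i$, a $1$-run of length $2^i$ starts at $\tau$ with $\PP$-probability at least $c_1$. If $\theta_\tau$ is within $\rho_i$ of $\Theta_i$, a $2$-run of length $M_i^2$ starts at $\tau$ with $\PP_i$-probability at least $c_1$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Except with the stated probability, $s$ is at distance at least $2^{-i^2}$ from the boundary of the cube. Since $t$ is regular, $|W_tD\sigma_te|\ge|e|/2$. So Lemma \ref{lem:cross} applies with $B=C4^{i^2}$.

(b) The point $x_\tau$ is distributed on a fixed admissible disc in $X$, with density at least $1/K$ relative to the uniform law. By (Ind), the next $2^i$ forces are independent of $x_\tau$ and have their usual law given $\xi_{<i}$. If $\theta_\tau\in\Theta_i$, the expected proportion of the disc that starts a $1$-run of length $2^i$ is at least $c/2$. This gives the first assertion.

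Changing the phase by $\rho_i$ changes a segment of length $M_i^2$ by at most $e^{CM_i^2}\rho_i$. The second assertion follows from (Per) and \eqref{eq:dom}.
\end{proof}

\subsection{Runs of polynomial length}

Call a time $t$ \emph{$i$-wasted} if both of the following hold:
\begin{itemize}
\item for some $\tau\in[t+i^3,t+i^4]$, the segment $[t,\tau]$ is a $3$-link and $\theta_\tau\in\Theta_i$;
\item no $3$-run with length in $[M_i,M_i^2]$ meets $[t-2,t+i^4]$.
\end{itemize}

\begin{lem}\label{lem:waste}
There is an a.s.\ finite $i_0(\xi)$ such that for each $(\theta,x)$, almost surely, the following holds for all large $n$. If $i_0(\xi)\le i\le\log_2n$, then $[0,2n]$ contains at most $2^{-i/200}n$ times that are $i$-wasted.
\end{lem}

\begin{proof}
Write $M=M_i$. Being wasted is a property of a segment of length at most $3M^2$ around $t$. Let $\Uc_i$ be the set of these segments. By (Per), a segment in $\Uc_i^i$ has a $4$-link $[t,\tau]$ with $\theta_\tau$ within $\rho_i$ of $\Theta_i$, and no $2$-run with length in $[M,M^2]$ meets $[t-2,t+i^4]$.

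Fix the lag $\tau-t$ and the residue of $t$ modulo $2M$. There are at most $2Mi^4$ such classes. Let $N$ count the occurrences before time $2^i$ in one class.

Perform trials in this class successively, as follows. At the trial $(i,t,\tau)$, let $L$ be the length of the longest $2$-run from $\tau$, capped at $M^2$, with $L=0$ if there is none. The next trial is at the first time $t'$ of the class with $t'-2>\tau+L$. Its $\sigma$-algebra $\Gc$ determines all earlier outcomes. A time of the class is skipped only if $L\ge M$, and in that case the skipped time does not contribute to $N$.

Call a trial a \emph{success} if $L=M^2$. Call it a \emph{failure} if $L<M$, the segment $[t,\tau]$ is a $4$-link, and $\theta_\tau$ is within $\rho_i$ of $\Theta_i$. Then $N$ is at most the number of failures, and there are at most $2^i/M^2+1$ successes. By Lemma \ref{lem:trial},
\[
\PP_i(\text{success}\mid\Gc)\ge c_1\big(\PP_i(\text{failure}\mid\Gc)-J2^{-i^2}\big).
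\]
Assign the factor $1+c_1/2$ to a failure, $1/2$ to a success, and $1$ to any other trial. Each factor has conditional mean at most $1+J2^{-i^2}$. Multiplying the factors gives
\[
\EE_i\big[(1+c_1/2)^N\,\big|\,\xi_{<i}\big]\le(1+J2^{-i^2})^{2^i}\,2^{2^i/M^2+1}\le\exp(2^{i+1}/M^2).
\]
By H\"older's inequality over the classes, \eqref{eq:hyp} holds with
\[
\kappa_i=\frac{\log(1+c_1/2)}{2Mi^4},\qquad\beta_i=\frac{Ci^4}{M}.
\]
Apply Proposition \ref{prop:transfer} at time $3n$. The first $t_0(x)+3M^2$ times are negligible.
\end{proof}

From now on we consider only $\xi$ with $\Leb(O_4\setminus\Theta(\xi))<b/4$. This holds whenever the template is adapted to a measure. By martingale convergence and Fubini's theorem, for a.e.\ $\xi$, almost every point of $\Theta(\xi)$ lies in $\Theta_i$ for all large $i$. So there is $i_*(\xi)$ such that
\[
\Theta_*=\bigcap_{i\ge i_*}\Theta_i\qquad\text{satisfies}\qquad\Leb(O_4\setminus\Theta_*)<b/4 .
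\]

Call an interval of times \emph{clean} if $\theta_t\in O_4\setminus\Theta_*$ for a proportion less than $b/3$ of its times. Call a return \emph{good} if $\theta_t\in\Theta_*$. A long clean run of length $L$ has at least $bL/2$ good returns. If $i$ is large and $L\ge i^4$, such a run has the following two properties.
\begin{itemize}
\item[(C1)] At least $bL/4$ good returns $t$ are followed by a good return in $[t+i^3,t+i^4]$.
\item[(C2)] There are at least $b^2Li^4/100$ pairs of good returns with lag in $[i^3,i^4]$.
\end{itemize}
To see this, cut the run into intervals of length $i^4$. For (C1), discard the last $i^3$ good returns of each interval. For (C2), apply the Cauchy--Schwarz inequality and discard the at most $Li^3$ pairs with a shorter lag.

\begin{lem}\label{lem:poly}
There is $L=L(\xi)$ such that the following holds for a.e.\ $(\xi,\theta,x)$. If the orbit starts $1$-runs of length $L$ with upper frequency greater than $\zeta$, then for infinitely many $n$, clean $3$-runs in $[0,2n]$ of length at least $\frac12n^{1/300}$ cover at least $\zeta n/6$ times.
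\end{lem}

\begin{proof}
Take $i_1\ge\max(i_0,i_*)$, to be chosen large, and put $i_j=3^{j-1}i_1$ and $L=M_{i_1}$. Say that a $3$-run has \emph{order} $j$ if its length lies in $[M_{i_j},M_{i_j}^2]$. Let $n$ be large and such that more than $\zeta n$ runs of order $1$ start in $[0,n]$. Let $m$ be the largest index with $2^{i_m}\le n$. Runs of order $m$ have length at least $\frac12n^{1/300}$.

Call a run $I$ of order $j<m$ \emph{terminal} if no run of order $j+1$ comes within distance $2|I|$ of it. If $I$ is not terminal, then $2I\subset2I'$ for a run $I'$ of order $j+1$, since $I'$ is far longer than $I$. Here $2I$ is the concentric interval of twice the length. So each of the starting times lies in $2I$ for some run $I\subset[0,2n]$ of one of three kinds: not clean, clean and terminal, or clean and of order $m$. Doubling a family of intervals multiplies the size of their union by at most $3$.

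Consider the set of $\theta$ for which $0$ lies in an unclean interval of length at least $L$. By Birkhoff's theorem in both time directions, its measure $\omega(L)$ tends to $0$ as $L\to\infty$. For a.e.\ $\theta$, runs of the first kind therefore cover at most $2n\omega(L)+o(n)$ times.

By (C1), a proportion at least $b/4$ of a clean terminal run of order $j$ is $i_{j+1}$-wasted. A finite family of intervals has a subfamily of multiplicity at most $2$ with the same union. So by Lemma \ref{lem:waste}, runs of the second kind cover at most $Cn\sum_j2^{-i_j/200}$ times.

Choose $i_1$, depending only on $\xi$, so that these two amounts add up to less than $\zeta n/6$. The lemma follows.
\end{proof}

\subsection{Very long runs}

\begin{lem}\label{lem:ext}
Fix $(\theta,x)$, strictly increasing levels $i_l$, and times
\[
u_l\le t_l<\tau_l<t_{l+1}-1,\qquad t_l+i_l^3\le\tau_l\le2^{i_l}.
\]
Almost surely the following implication holds. Suppose that for infinitely many $l$, both $[u_l,\tau_l]$ and $[t_l,\tau_l]$ are $3$-links and $\theta_{\tau_l}\in\Theta_{i_l}$. Then for infinitely many $l$, the segment $[u_l,\tau_l]$ is $4$-hyperbolic with regular endpoints, and a $1$-run of length $2^{i_l}$ starts at $\tau_l$.
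\end{lem}

\begin{proof}
Let $A_l$ be the event that $\theta_{\tau_l}\in\Theta_{i_l}$, the trial $(i_l,t_l,\tau_l)$ is valid, and $[u_l,\tau_l]$ is a $3$-link for some point of its crossing. The diameter bounds for crossings and (Per) show that on $A_l$, for large $l$, the segment $[u_l,\tau_l]$ is $4$-hyperbolic with regular endpoints. By Lemma \ref{lem:trial}(a), the hypothesis implies almost surely that $A_l$ occurs infinitely often.

Let $A'_l\subset A_l$ be the event that, in addition, a $1$-run of length $2^{i_l}$ starts at $\tau_l$. The $\sigma$-algebras $\Gc_l$ of the trials increase and together determine $\xi$. Also $A_l\in\Gc_{l+1}$. Since $A_l$ is a union of interiors of crossings, Lemma \ref{lem:trial}(b) gives $\PP(A'_l\mid\Gc_l)\ge c_1\PP(A_l\mid\Gc_l)$.

Decompose according to the first $l\ge m$ for which $A_l$ occurs. For $m\ge m_0$ this gives
\[
\PP\Big(\bigcup_{l\ge m_0}A'_l\,\Big|\,\Gc_m\Big)\ge c_1\,\PP(A_l\text{ infinitely often}\mid\Gc_m).
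\]
Let $m\to\infty$ and apply L\'evy's zero-one law. Since $m_0$ is arbitrary, the lemma follows.
\end{proof}

\begin{lem}\label{lem:long}
For a.e.\ $(\xi,\theta,x)$ satisfying the frequency condition of Lemma \ref{lem:poly}, there is a sequence of triples $(u,t,L')$ with $u\to\infty$ such that:
\begin{itemize}
\item $[u,t]$ is $4$-hyperbolic with regular endpoints;
\item a $1$-run of length $L'$ starts at $t$;
\item $e^{Cu}+t=o(L')$ for every $C$.
\end{itemize}
\end{lem}

\begin{proof}
We choose the times in Lemma \ref{lem:ext} at random, independently of each other and of $(\xi,\theta,x)$. By Fubini's theorem that lemma still applies. Let $q$ be a large integer depending on $\zeta$ and $b$.

For large $l$ let $i_l=\lfloor2^{l/2000}\rfloor$. Choose $u_l=t_l$ uniformly in $(2^{l-q},2^l]$, and the lag $\tau_l-t_l$ uniformly in $[i_l^3,i_l^4]$. Let $n$ be as in Lemma \ref{lem:poly}, and let $2n\le2^l<4n$. Among the runs given by that lemma, select disjoint ones covering at least $\zeta n/12$ times. By (C2), the probability that $t_l$ and $\tau_l$ are good returns of one of them is bounded below.

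Almost surely this happens for infinitely many $l$, and hence for infinitely many $l$ in one class modulo $q+2$. Lemma \ref{lem:ext} applies to each such class. So for infinitely many $l$, a $1$-run of length $2^{i_l}$ starts at $\tau_l\le2^{l+1}$. By Birkhoff's theorem these runs are eventually clean.

Now repeat the argument with levels $i'_l=\lfloor2^{i_l/5}\rfloor$. Take $u'_l=\tau_l$, choose $t'_l$ uniformly in $(2^{i_l-q},2^{i_l}]$, and choose the lag uniformly in $[(i'_l)^3,(i'_l)^4]$. By (C2), almost surely $t'_l$ and $\tau'_l$ are good returns of the runs just found, for infinitely many $l$. Lemma \ref{lem:ext} gives triples with
\[
u=\tau_l\le2^{l+1},\qquad t=\tau'_l\le2^{i_l+1},\qquad L'=2^{i'_l}.
\]
Here $u$ and $\log t$ are at most polynomial in $i_l$, while $\log L'$ is exponential in $i_l$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Proposition \ref{prop:capture}]
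The null sets discarded so far depend only on the template and on $\zeta$. Fix a typical $\xi$, a measure $\nu$ to which the template is adapted, and a typical $\theta$.

Let $v_1,\dots,v_k$ be independent centered Gaussian vectors with covariance $Q^2$. Almost surely they are linearly independent and lie in the Cameron--Martin space of $\gamma$. Consider the plane of initial conditions $\sigma_0(e)=x+\sum_je_jv_j$.

\emph{Step 1: the initial condition lies in infinitely many crossings.} Let $x$ satisfy (H4) and the conclusion of Lemma \ref{lem:long}, and take one of the triples $(u,t,L')$. Recall that $\Leb(O_4\setminus\Theta_\nu)<b/4$. So by Birkhoff's theorem, when $L'$ is large the run has a return $\tau\ge t+bL'/4$ with $\theta_\tau\in\Theta_\nu$. Let $F_t$ and $W_t$ be as in Lemma \ref{lem:cross} for the link $[t,\tau]$.

The time $t$ is regular for both systems of charts. Hence $F_t$ is also a graph of norm at most $1/2$ in the charts of $[u,t]$. Pull it back to $F_u$, with projection $W_u$. Then $W_tDS^{t-u}(x_u)=AW_u$, where $A$ is a linear isomorphism between $k$-dimensional spaces and $\|A^{-1}\|\le C$.

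Let $P$ be the orthogonal projection onto $E$. Since $u$ is regular, for each unit vector $e\in E^u_t$ the vector $w=W_u^*A^*e$ satisfies $|w|\ge C^{-1}$ and $|Pw|\ge C^{-1}|w|$. By (H4),
\[
\big|Q\,(W_tDS^t(x))^*e\big|\ge\exp(-e^{Cu}).
\]
So the independent Gaussian vectors $W_tDS^t(x)v_j$ have covariance at least $\exp(-2e^{Cu})$ times the identity. With probability tending to $1$, the least singular value of $W_tD\sigma_t(0)$ is therefore at least $t^{-1}\exp(-e^{Cu})$. For a.e.\ $v$, this holds for infinitely many triples.

The first two derivatives of $\sigma_t$ are at most $e^{Ct}$ on a ball of radius $e^{-Ct}$. So Lemma \ref{lem:cross} applies with $\log B=O(e^{Cu}+t)=o(\tau-t)$. It gives a crossing of diameter at most $e^{-\la(\tau-t)/3}$. Since $t=o(\tau)$, the diameter bounds also hold before time $t$. Thus, for a.e.\ $v$, the point $x$ lies in crossings for $\sigma_0$ at arbitrarily large times $\tau$ with $\theta_\tau\in\Theta_\nu$.

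\emph{Step 2: almost every such point is in the basin.} Fix $v$ and one of the parallel planes. Choose $m$ with $\|\pi\|Ke^{-\la m/4}<1$, and fix a residue class modulo $m$. Let $Z$ be a bounded measurable set of points of the plane that lie outside the basin of $\nu$ and have the property in Step 1, with times $\tau$ in this class. We show that $\Leb Z=0$.

Let $\mathcal O\supset Z$ be open. Cover $Z$ by such crossings contained in $\mathcal O$. By the core of a crossing we mean the preimage of the core of its disc. Go through the crossings in order of increasing $\tau$, and discard each one whose core meets the core of one already kept.

A discarded crossing is contained in that kept one. Indeed, it is connected, and at the earlier time its image under $\pi$ has diameter less than $r$. So the kept crossings cover $Z$ and have disjoint cores.

By Proposition \ref{prop:adapt}(b), the core of a crossing $V$ meets the basin in measure at least $(c/K)\Leb V$. Hence
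\[
\Leb(\mathcal O\setminus Z)\ge(c/K)\Leb Z .
\]
Since $\mathcal O$ is arbitrary, $\Leb Z=0$.

The conditional measures of $\gamma$ on the parallel planes are absolutely continuous. Fubini's theorem in $(x,v)$ now completes the proof.
\end{proof}

\section{The Navier--Stokes equations}

Consider a flat two-dimensional torus with mean-zero velocity fields, or a smooth bounded planar domain with no-slip boundary conditions. Let $H=U$ be the usual space of divergence-free $L^2$ fields, let $A$ be the Stokes operator, and let $V=D(A^{1/2})$, with norm $\|\cdot\|$. For a viscosity $\varkappa>0$, let $S(x,\eta)=u(1)$, where
\[
u'+\varkappa Au+B(u,u)=\eta,\qquad u(0)=x .
\]

\noindent
{\bf Theorem D.} {\it Let $\gamma$ be a Gaussian measure with $\gamma(V)=1$ and $Q\ge cA^{-s}$ for some $c,s>0$. For instance, $\gamma$ may be centered with $Q=A^{-s}$, $s>2$. Then (H1)--(H4) hold for every $\varkappa>0$, and hence so do Theorems A, B and C.}

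\medskip
If the $e_j$ of Sect.~2.1 are Stokes eigenfunctions, the perturbation $g-g_0$ is smooth in space as well as in time.

\begin{proof}
Conditions (H1) and (H2) are classical: smooth dependence on the data, backward uniqueness, the energy inequality, and smoothing into $V$; see \cite{Te}. We also use that for forces in a bounded subset of $\Ec$, the quantities $\|u(t)\|$ and $\int_t^{t+1}|Au|^2$ are bounded for $t$ away from $0$, and for all $t\ge0$ if $x\in V$.

For (H3), let $v\in D(A)$ and $w(t)=\chi(t)v$, where $\chi$ is smooth, vanishes near $0$, and has $\chi(1)=1$. The force $w'+\varkappa Aw+B(u,w)+B(w,u)$ lies in $\Ec$, and $D_\eta S$ maps it to $v$.

For (H4) we use the Dirichlet quotient method of \cite{BT}. Let $x\in V$. In reversed time, a solution of the adjoint linearized equation satisfies
\[
z'+\varkappa Az=f,\qquad|f|\le2|u|_{L^\infty}\|z\|,
\]
as one sees by integrating by parts. Put $N=\|z\|^2/|z|^2$. Then
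\[
\tfrac12N'|z|^2+\varkappa|(A-N)z|^2=\langle f,(A-N)z\rangle .
\]
It follows that
\[
N'\le C|u|^2_{L^\infty}N,\qquad(\log|z|)'\ge-\varkappa N-2|u|_{L^\infty}N^{1/2}.
\]
In particular, $(D_xS)^*$ is injective at points of $V\times\Ec$.

The pairs $(x_{n-1},\eta_{n-1})$ lie in a compact subset of $H\times\Ec$ that is bounded in $V\times\Ec$. The set $\{|w|\le1,\ |Pw|\ge\kappa\}$ is weakly compact and does not contain $0$. Since $(D_xS)^*$ is compact and injective, $|(D_xS)^*w|$ is bounded below on these sets. By parabolic smoothing, $\|(D_xS)^*w\|$ is bounded above. So $N\le C$ after one backward step.

Because $\int_0^n|u|_{L^\infty}^2\le Cn$, the vector $z=(DS^n(x))^*w$ has $N\le e^{Cn}$ and $|z|\ge\exp(-e^{Cn})$. Finally, by Jensen's inequality,
\[
|Qz|\ge c\,\langle A^{-s}z,z\rangle/|z|\ge cN^{-s}|z| .\qedhere
\]
\end{proof}

\subsection*{Appendix: Proof of Lemma \ref{lem:yomdin}}

The argument is Yomdin's \cite{Y}. We check that the dimension of $H$ plays no role. Let $I=[-1,1]^k$. We use the following algebraic lemma \cite{G,B1}. If $P:I\to\R^m$ is a polynomial of degree at most $r$, then $\{|P|\le2\}$ is covered by the images of at most $C(k,r,m)$ maps $\psi:I\to I$ of class $C^r$, such that $\psi$ and $P\circ\psi$ have derivatives of orders $1,\dots,r$ bounded by $1$.

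Call a map $I\to H$ \emph{$\delta$-small} if its derivatives of orders $1,\dots,r$ are bounded by $\delta$. Suppose that $\|D^r\sigma\|\le A\delta$ with $A\ge1$. We claim that the preimage under $\sigma$ of a closed ball of radius $\delta$ is covered by the images of at most $C_{k,r}A^{k/r}$ maps $\psi$ for which $\sigma\circ\psi$ is $\delta$-small.

To see this, assume that the ball is the unit ball. Cut $I$ into $C_{k,r}A^{k/r}$ cubes and rescale each to $I$. On each cube we can arrange that $\sigma=P+R$, where $P$ is a Taylor polynomial of degree less than $r$ and $\|R\|_{C^r}\le1$. The coefficients of $P$ span a Euclidean space whose dimension is bounded in terms of $k$ and $r$. Since $\{|\sigma|\le1\}\subset\{|P|\le2\}$, the algebraic lemma gives maps $\psi$ for which the derivatives of $\sigma\circ\psi$ are bounded by $C_{k,r}$. One more subdivision proves the claim.

Now let $\sigma$ be $\delta$-small with values in $X$. By the chain rule,
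\[
\|D^r(S^p\circ\sigma)\|\le D^p\delta+C_{p,r}\delta^2\le2D^p\delta
\]
if $\delta$ is small enough in terms of $p$ and $r$. Choose $r$, and then $p$, so that $C_{k,r}(2D^p)^{k/r}\le e^{\e p}$. Then choose $\delta$.

Apply the claim once every $p$ steps. The domain of integration in the lemma is then covered by the images of at most $e^{\e n}$ maps $\psi$ with $\|D(S^n\circ\sigma\circ\psi)\|\le D^p\delta$. The area formula gives the result. \qed

\end{document}
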